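\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Strong solutions and exceptional times for the fractional stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The density of the one-dimensional stable superprocess of index $\alpha\in(1,2)$ solves $\partial_tX=\Delta_\alpha X+X^\gamma\dot W$ with $\gamma=1/2$. We study the nonnegative solutions of this equation for all $\gamma\in(0,1)$. We prove that pathwise uniqueness holds if and only if $\gamma\ge(1+\alpha)/(2\alpha)$, and that below this value no solution is a function of the noise. In particular, the equation of the stable superprocess has no strong solution. We also show that the superprocess is critical for instantaneous propagation. For $\gamma>1/2$ the support is the whole line at all positive times before extinction. For $\gamma<1/2$ it is compact at each fixed time, which confirms a conjecture of Hughes and Ortgiese, and the exceptional times at which it is the whole line have Hausdorff dimension $(1+\alpha-2\gamma)/(2\alpha(1-\gamma))$.
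\end{abstract}

\section{Introduction}

Fix $\alpha\in(1,2)$. Let $\Delta_\alpha=-(-\Delta)^{\alpha/2}$ be the generator of the symmetric $\alpha$-stable process on $\R$, with transition density $p_t$ and semigroup $P_t$. The Dawson--Watanabe superprocess with this motion describes a critically branching population whose members move by jumps. By Konno and Shiga \cite{KS88}, it has a continuous density, which solves the case $\gamma=1/2$ of
\begin{equation}\label{spde}
\frac{\partial X(t,x)}{\partial t}=\Delta_\alpha X(t,x)+X(t,x)^\gamma\,\dot W(t,x),\qquad X\ge0.
\end{equation}
Here $W$ is a space-time white noise. Throughout, $\gamma\in(0,1)$, and the initial function $X_0$ is nonnegative, continuous, compactly supported and not identically zero.

A \emph{solution} is a nonnegative, continuous, adapted random field $X_t(x)=X(t,x)$ on a filtered space $(\Omega,\cF,\cF_t,\P)$ carrying an $(\cF_t)$-white noise $W$, such that $\E X(t,x)^2$ is bounded on $[0,T]\times\R$ for each $T$, and
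\[
X(t,x)=P_tX_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)X(s,y)^\gamma\,W(ds,dy).
\]
Solutions exist by the usual tightness argument \cite{Shi94}: one approximates $z^\gamma$ by Lipschitz functions vanishing at $0$, for which the solutions are nonnegative \cite{CK17}. A solution is \emph{strong} if it is adapted to the augmented filtration of $W$. \emph{Pathwise uniqueness} means that two solutions on one filtered space, with the same noise and initial function, coincide.

Write $S(f)$ for the closed support of $f$, $\dim$ for Hausdorff dimension, and $\zeta=\zeta_X=\inf\{t:X_t\equiv0\}$ for the extinction time. Jumps make the superprocess spread at infinite speed, a property known as instantaneous propagation.

\begin{thmx}[Perkins \cite{Per90}]\label{tA}
If $\gamma=1/2$, then $\P(S(X_t)=\R\mid X_t\not\equiv0)=1$ for each $t>0$.
\end{thmx}

Perkins conjectured that the support is nevertheless compact at some random times. Tribe \cite{Tri92} found such times for superprocesses of index less than $1/2$, and Hong and Mytnik \cite{HM22} for index less than $2/3$. The latter authors have now treated all indices and dimensions. In our setting their result is the following.

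\begin{thmx}[Hong--Mytnik \cite{HM26}]\label{tB}
If $\gamma=1/2$, then with probability one the set $\{t\in J:S(X_t)\text{ is compact}\}$ has dimension one for every nonempty open interval $J\subset(0,\zeta)$.
\end{thmx}

Behind these results is a competition. Jumps act as immigration into any empty region, while the noise destroys almost all of the immigrants. Two questions arise.

The first is whether the noise determines which immigrants survive, that is, whether \eqref{spde} has a strong solution. For the ordinary Laplacian, Mytnik and Perkins \cite{MP11} proved pathwise uniqueness for coefficients of H\"older index above $3/4$, and Li, Xiong and Yang \cite{LXY26} reached $3/4$. Below $3/4$, uniqueness fails for signed solutions \cite{MMP14}. Nonnegative solutions are harder. With an added immigration term, nonuniqueness was proved for $\gamma<1/2$ by Burdzy, Mueller and Perkins \cite{BMP10} and for $\gamma=1/2$ by Chen \cite{Che15}. Without immigration, the case of super-Brownian motion was settled, also negatively, only very recently \cite{SBM26}. These works do not locate the threshold for nonnegative solutions, and they do not cover jumps.

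The second question is how the competition depends on $\gamma$. For the Laplacian, the support remains compact for every $\gamma<1$ \cite{MP92,Kry97}. Hughes and Ortgiese \cite{HO26} studied a lattice analogue of \eqref{spde} with $\gamma<1/2$. They proved that the support is compact at almost every time and, in a special case, unbounded at a dense set of times. They conjectured the same for \eqref{spde}, and asked for the dimension of the exceptional set in their model.

In this paper we answer both questions for \eqref{spde}. Set
\[
\gamma_*=\frac{1+\alpha}{2\alpha}\in\Big(\frac34,1\Big),\qquad d_*=\frac{1+\alpha-2\gamma}{2\alpha(1-\gamma)}.
\]

\begin{theorem}\label{t1}
(i) If $\gamma<\gamma_*$, then \eqref{spde} has no strong solution, and pathwise uniqueness fails. This applies in particular to the stable superprocess.

(ii) If $\gamma\ge\gamma_*$, then pathwise uniqueness holds, and every solution is strong.
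\end{theorem}

Part (i) is the main assertion. Part (ii) is a stable counterpart of \cite{MP11,LXY26} for the power coefficient, and shows that (i) is sharp. The next two theorems hold for every solution, and show that the picture given by Theorems \ref{tA} and \ref{tB} occurs only at $\gamma=1/2$.

\begin{theorem}\label{t2}
If $\gamma>1/2$, then with probability one $S(X_t)=\R$ for all $t\in(0,\zeta)$.
\end{theorem}

\begin{theorem}\label{t3}
Let $\gamma<1/2$. For each $t>0$, the set $S(X_t)$ is almost surely compact. Moreover, with probability one, for every nonempty open interval $J\subset(0,\zeta)$,
\[
\dim\{t\in J:S(X_t)=\R\}=\dim\{t\in J:S(X_t)\text{ is unbounded}\}=d_*.
\]
\end{theorem}

\begin{remark}
Here is a heuristic account of the exponents. Let
\[
\theta=\frac{\alpha-1}{2(1-\gamma)},\qquad\text{so that}\qquad d_*=\frac{1+\theta}{\alpha}.
\]
By scaling, a cluster of width $\ell$ has height $\ell^\theta$, mass $\ell^{1+\theta}$ and lifetime $\ell^\alpha$. Immigration at unit rate therefore sustains about $\ell^{\alpha-1-\theta}$ such clusters per unit length, and they cover a fraction $\ell^{\alpha-\theta}$ of space. The number tends to zero with $\ell$ exactly when $\gamma<1/2$, and the fraction does so exactly when $\gamma<\gamma_*$. Clusters of lifetime $\tau$ are born at rate $\tau^{-d_*}$, which explains the dimension.
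\end{remark}

The view of jumps as immigration comes from \cite{HM22}, and the idea that immigration can seed different clusters in two solutions comes from \cite{BMP10,MMP14,Che15}. We do not decompose solutions into clusters, however. To prove Theorem \ref{t1}(i), we suppose that $X$ is strong and resample the noise on $\{0<X\le\eps\}$. The resulting solution $Y$ must converge to $X$ as $\eps\downarrow0$. On the other hand, $X$ and $Y$ are uncorrelated where both are small, and an induction over scales shows that their covariation stays negligible up to a scale which does not depend on $\eps$. For Theorem \ref{t3} we follow Krylov \cite{Kry97} and \cite{HO26} in playing a lower bound on quadratic variation against nonnegativity. We apply it on time windows shrinking to a point.

\medskip\noindent\textbf{Organization of the paper.} Section \ref{s2} derives the theorems from four estimates. The estimate on the covariation of two solutions is proved in Section \ref{s3}, and two estimates on small clusters in Section \ref{s4}. A moment bound is proved in the Appendix.

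\medskip\noindent\textbf{Notation and convention on constants.} We write $\la f,g\ra=\int fg\,dx$, and $[M]$ and $[M,N]$ for quadratic variation and covariation. For an interval $I$, we let $x_I$ be its centre, $|I|$ its length and $kI$ the concentric interval of length $k|I|$. The letters $c,C$ stand for positive constants which may vary from one occurrence to the next.

\section{Proof of the main results}\label{s2}

\subsection{Martingales and a moment bound}

Put $w_b(x)=(b+|x|)^{-1-\alpha}$ and $w=w_1$. By \cite{BG60},
\begin{equation}\label{ker}
c\,t\,w_{t^{1/\alpha}}(x)\le p_t(x)\le C\,t\,w_{t^{1/\alpha}}(x).
\end{equation}
In particular $w*w\le Cw$, and $P_tw\le Cw$ for bounded $t$. Let $0\le\phi\in C_c^\infty$ be nonzero. Wherever $\phi(x)=0$, we have $\Delta_\alpha\phi(x)=c_\alpha\int\phi(y)|x-y|^{-1-\alpha}dy>0$. So the continuous function $\Delta_\alpha\phi/w$ is positive on the zero set of $\phi$ and has a positive limit at infinity. Hence, with constants depending on $\phi$,
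\begin{equation}\label{gen}
|\Delta_\alpha\phi|\le Cw,\qquad \Delta_\alpha\phi\ge cw-C\phi.
\end{equation}

Let $X$ be a solution. Burkholder's inequality bounds the moments of order $k$ in terms of those of order $k\gamma$, so all moments are bounded on $[0,T]\times\R$. Kolmogorov's criterion on the sets $[0,T]\times[j,j+1]$ and the Borel--Cantelli lemma then give
\begin{equation}\label{growth}
\sup_{t\le T}X(t,x)\le C(\omega)(1+|x|)^{1/2}.
\end{equation}
Thus $\la X_t,f\ra$ is continuous in $t$ whenever $|f|\le Cw$. By the stochastic Fubini theorem, for $\phi\in C_c^\infty$ and $s\le t$,
\begin{align}
\la X_t,\phi\ra&=\la X_0,\phi\ra+\int_0^t\la X_r,\Delta_\alpha\phi\ra\,dr+\int_0^t\!\!\int\phi\,X^\gamma\,dW,\label{weak}\\
P_{t-s}X_s(x)&=P_tX_0(x)+\int_0^s\!\!\int p_{t-r}(x-y)X(r,y)^\gamma\,W(dr,dy).\label{mart}
\end{align}
So $s\mapsto P_{t-s}X_s(x)$ is a nonnegative continuous $L^2$ martingale. The same holds for $\la X_s,P_{t-s}1_I\ra$ if $I$ is a bounded interval. After a stopping time $\sigma$, we may use \eqref{mart} with $\cF_\sigma$-measurable $t$ and $x$. Optional stopping shows that $X_t\equiv0$ for $t\ge\zeta$.

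Set $h(\tau)=\tau^{\theta/\alpha}$. We record that
\begin{equation}\label{scal}
h(\tau)^{2-2\gamma}=\tau^{1-1/\alpha},\qquad \tau^{1/\alpha}h(\tau)=\tau^{d_*},\qquad h(\tau)^{1-2\gamma}\tau^{d_*}=\tau .
\end{equation}
Also, $\gamma\ge\gamma_*$ if and only if $\theta\ge\alpha$, and $\gamma<1/2$ if and only if $d_*<1$.

\begin{lemma}\label{lmom}
Let $X$ be a solution, let $Y$ be either $0$ or a solution with the same noise, and put $D=X-Y$. Fix $t=s+\tau$ with $s\ge0$, $\tau>0$, and fix $x\in\R$. Write
\[
h=h(\tau),\qquad A=P_\tau|D_s|(x),\qquad N=D(t,x)-P_\tau D_s(x).
\]
Let $\|\cdot\|_k$ denote the $L^k$ norm conditional on $\cF_s$. For $k\ge2$ there is $C=C(\alpha,\gamma,k)$ such that
\begin{gather}
\|N\|_k\le C(A+h)^\gamma h^{1-\gamma},\label{m1}\\
\int_s^t\!\!\int p_{t-r}(x-y)^2\,\|D(r,y)\|_k^2\,dy\,dr\le C\tau^{1-1/\alpha}(A+h)^2.\label{m2}
\end{gather}
In particular,
\begin{equation}\label{m3}
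\|X(t,x)\|_k\le C\big(P_\tau X_s(x)+h(\tau)\big).
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app}. We will also use the Yamada--Watanabe theorem in the form given by Kurtz \cite{Kur14}: if a solution exists and pathwise uniqueness holds, then every solution is strong.

\subsection{Proof of Theorem \ref{t1}(i)}

Let $\gamma<\gamma_*$, and put
\[
\bar\gamma=\gamma\vee\tfrac12,\qquad \eta=\tfrac13(1+\alpha-2\alpha\bar\gamma)>0.
\]
For an interval $I$ of length $b$ and $j\in\{1,3,4\}$, let $\phi_j^I$ be a smooth function with $1_{jI}\le\phi_j^I\le1_{(j+1)I}$, obtained from a fixed function by translation and scaling. By \eqref{gen},
\begin{equation}\label{cut}
\phi_j^I\le Cb^{1+\alpha}w_b(\cdot-x_I),\qquad |\Delta_\alpha\phi_j^I|\le Cb\,w_b(\cdot-x_I).
\end{equation}

Consider two solutions $X,Y$ on one filtered space, both starting from $X_0$, but possibly driven by different noises. Put
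\[
U=X+Y,\qquad \Lambda_t(I)=\la U_t,w_{|I|}(\cdot-x_I)\ra .
\]
We say that $X$ and $Y$ are \emph{$\eps$-decoupled} if there is a predictable field $\Gamma$ such that $0\le\Gamma\le X^\gamma Y^\gamma$, $\Gamma=0$ on $\{U\le\eps\}$, and
\[
d\big[\la X,\phi\ra,\la Y,\psi\ra\big]_t=\la\Gamma_t,\phi\psi\ra\,dt\qquad\text{for all }\phi,\psi\in C_c^\infty.
\]
The following estimate is proved in Section \ref{s3}. Its constants do not depend on $\eps$.

\begin{proposition}\label{pkey}
There are $b_*,C>0$, depending only on $\alpha$ and $\gamma$, with the following property. Let $X,Y$ be $\eps$-decoupled for some $\eps>0$. Let $\lambda\ge1$, and let $I$ be an interval of length $b\le b_*$ with $X_0=0$ on $5I$. Let $T\le b^\alpha$ be a stopping time such that $U\le1$ on $[0,T]\times5I$ and $\Lambda_t(I)\le\lambda$ on $[0,T]$. Then
\[
\E\big[\la X_T,\phi_1^I\ra\la Y_T,\phi_1^I\ra\big]\le C\lambda^4b^{2+2\alpha+\eta},\qquad
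\E\int_0^T\!\!\int_{2I}U\le C\lambda^3b^{1+2\alpha+\eta}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t1}(i) assuming Proposition \ref{pkey}]
By the Yamada--Watanabe theorem, it suffices to show that there is no strong solution. Suppose that $X$ is one. Identify $W$ with the sequence of Brownian motions $W_t(e_i)$, where $(e_i)$ is an orthonormal basis of $L^2(\R)$. Then $X=\Phi(W)$ for a measurable map $\Phi$ into $C(\R_+\times\R)$. Enlarge the space by an independent white noise $W'$, and set
\[
W^\eps=1_{B_\eps^c}\,W+1_{B_\eps}\,W',\qquad B_\eps=\{(t,x):0<X(t,x)\le\eps\}.
\]
By L\'evy's characterization, $W^\eps$ is a white noise for the enlarged filtration. Hence $Y=Y^\eps=\Phi(W^\eps)$ is a solution driven by $W^\eps$, with the same law as $X$. The pair $X,Y$ is $\eps$-decoupled, with $\Gamma=1_{\{X>\eps\}}X^\gamma Y^\gamma$.

Since $1_{B_\eps}\to0$ pointwise, $W^\eps\to W$ in probability as $\eps\downarrow0$. All these noises have the same law, and by Lusin's theorem $\Phi$ is continuous on compact sets of probability arbitrarily close to one. Therefore
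\begin{equation}\label{conv}
Y^\eps\to X\quad\text{locally uniformly, in probability.}
\end{equation}

Fix $x_0\notin S(X_0)$ and a compact interval $J$ on which $X_0>0$. Let $I$ have centre $x_0$ and small length $b$. Let $T$ be the minimum of $b^\alpha$ and the first time at which
\[
\Lambda_t(I)\ge\lambda,\quad\text{or}\quad\max_{5I}U_t\ge1,\quad\text{or}\quad\int_JX_t\le\frac12\int_JX_0 .
\]
For $t\le b^\alpha$, \eqref{ker} shows that $\Lambda_t(I)$ is comparable to the nonnegative martingale $b^{-\alpha}P_{2b^\alpha-t}U_t(x_0)$. Its initial value is at most $C\int X_0(y)|y-x_0|^{-1-\alpha}dy<\infty$. So we can fix $\lambda\ge1$, independently of $b$ and $\eps$, such that the first alternative occurs by time $b^\alpha$ with probability at most $1/4$. By continuity, the probability of the other two tends to zero with $b$, uniformly in $\eps$. Thus $\E T\ge b^\alpha/2$ for small $b$.

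Put $Z^X=\la X,\phi_1^I\ra$ and $Z^Y=\la Y,\phi_1^I\ra$. The function $\Delta_\alpha\phi_1^I$ is nonnegative off $2I$, at least $cb$ on $J$, and at least $-Cb^{-\alpha}$ on $2I$. By \eqref{weak} and the second bound of Proposition \ref{pkey},
\[
\E Z^X_T\ge cb\,\E T-Cb^{-\alpha}\lambda^3b^{1+2\alpha+\eta}\ge c_1b^{1+\alpha}
\]
for small $b$. Jensen's inequality and the first bound now give
\[
\E\big[Z_T^X(Z_T^X-Z_T^Y)\big]\ge c_1^2b^{2+2\alpha}-C\lambda^4b^{2+2\alpha+\eta}.
\]
Fix $b$ so small that the right side is positive. It does not depend on $\eps$. Since $Z^X_T,Z^Y_T\le2b$, the left side tends to zero as $\eps\downarrow0$ by \eqref{conv}. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t1}(ii)}

Let $\gamma\ge\gamma_*$, so that $h(\tau)\le\tau$ for $\tau\le1$. Let $X,Y$ be solutions with the same noise and initial function. We must show that $D=X-Y$ vanishes.

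\medskip\noindent\emph{Step 1.} For each $t>0$ and $x$, we claim that $X(t,x)>0$ almost surely on $\{t<\zeta_X\}$. Put $V_s=P_{t-s}X_s(x)$. For $0<t-s\le1$, the Cauchy--Schwarz inequality and \eqref{m3} give
\[
\P(X(t,x)>0\mid\cF_s)\ge c\Big(\frac{V_s}{V_s+t-s}\Big)^2,
\]
and \eqref{ker} gives $V_s\ge c(t-s)\la X_s,w(\cdot-x)\ra$. On $\{t<\zeta_X\}$, the conditional probability therefore stays away from zero as $s\uparrow t$. It converges to $1_{\{X(t,x)>0\}}$ by L\'evy's zero-one law, and the claim follows. The same holds for $Y$.

\medskip\noindent\emph{Step 2.} Take $\tau<t\wedge1$ and $s=t-\tau$, and use the notation of Lemma \ref{lmom}. Put $a=P_\tau D_s(x)$, so that $|a|\le A$. We have
\[
|a+N|\le A+1_{\{|a|\ge A/2\}}\operatorname{sgn}(a)N+2|N|1_{\{|N|>A/2\}},
\]
as one sees by treating $|a|\ge A/2$ and $|a|<A/2$ separately. Since $\E(N|\cF_s)=0$,
\begin{equation}\label{kato}
\E|D(t,x)|\le P_\tau(\E|D_{t-\tau}|)(x)+2e_\tau(t,x),\qquad e_\tau(t,x)=\E\big[|N|;|N|>A/2\big].
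\end{equation}
Let $K\ge1$ and $k=2/(1-\gamma)$. On $\{A>K\tau\}$, \eqref{m1} gives
\[
\E\big[|N|1_{\{|N|>A/2\}}\,\big|\,\cF_s\big]\le(A/2)^{1-k}\|N\|_k^k\le CA(\tau/A)^2\le C\tau/K.
\]
Hence
\begin{equation}\label{err}
e_\tau(t,x)/\tau\le C/K+\E|N_K|,\qquad\text{where }N_K=\tau^{-1}N1_{\{A\le K\tau\}}.
\end{equation}
By \eqref{m1} again, $\E N_K^2\le CK^2$. In particular $e_\tau\le C\tau$.

\medskip\noindent\emph{Step 3.} Suppose that $\P(\zeta_X\vee\zeta_Y=t)=0$, which excludes only countably many $t$. We claim that $e_\tau(t,x)/\tau\to0$ as $\tau\downarrow0$. By \eqref{err} and the $L^2$ bound, it suffices to show that $N_K\to0$ in probability for each $K$. This follows if the quadratic variation
\[
q_\tau=\tau^{-2}1_{\{A\le K\tau\}}\int_{t-\tau}^t\!\int p_{t-r}(x-y)^2(X^\gamma-Y^\gamma)^2(r,y)\,dy\,dr
\]
tends to zero in probability. On $\{t>\zeta_X\vee\zeta_Y\}$ it vanishes for small $\tau$. On $\{t<\zeta_X\vee\zeta_Y\}$, Step 1 shows that $X\vee Y$ is bounded away from zero near $(t,x)$, so $|X^\gamma-Y^\gamma|\le C(\omega)|D|$ there. By \eqref{ker} and \eqref{growth}, the rest of the domain contributes at most $C(\omega)\tau^3$ to the integral. Thus, for small $\tau$,
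\[
q_\tau\le C(\omega)\Big(\tau+\tau^{-2}1_{\{A\le K\tau\}}\int_{t-\tau}^t\!\int p_{t-r}(x-y)^2D(r,y)^2\,dy\,dr\Big).
\]
By \eqref{m2}, the bracket has expectation at most $\tau+CK^2\tau^{1-1/\alpha}$, which tends to zero.

\medskip\noindent\emph{Step 4.} Fix $T>0$ and $x_0$, and set $u(t)=P_{T-t}(\E|D_t|)(x_0)$. This function is continuous on $[0,T]$, and $u(0)=0$. By \eqref{kato}, $u(t)-u(t-\tau)\le2P_{T-t}e_\tau(t,\cdot)(x_0)$. Integrating over $t\in[\tau,T]$, we get
\[
\frac1\tau\int_{T-\tau}^Tu-\frac1\tau\int_0^\tau u\le2\int_\tau^T\!\!\int p_{T-t}(x_0-x)\frac{e_\tau(t,x)}{\tau}\,dx\,dt .
\]
The right side tends to zero by dominated convergence. So $\E|D(T,x_0)|=u(T)=0$, which proves pathwise uniqueness. The Yamada--Watanabe theorem gives the remaining assertion.\qed

\subsection{Proof of Theorem \ref{t2}}

We use McKean's logarithmic argument. Fix a nonzero $0\le\phi\in C_c^\infty$. Put
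\[
Z_t=\la X_t,\phi\ra,\qquad \beta_t=\la X_t,\Delta_\alpha\phi\ra,\qquad \kappa_t=\sup_xX(t,x)^{2\gamma-1}\phi(x).
\]
These processes are continuous, $Z$ has drift $\beta$, and $d[Z]_t\le\kappa_tZ_t\,dt$. If $Z_t=0$ and $t<\zeta$, then $\kappa_t=0$ because $\gamma>1/2$, and $\beta_t>0$ by \eqref{gen}. In particular, $Z$ cannot vanish on a subinterval of $(0,\zeta)$.

If $Z$ has a zero in $(0,\zeta)$, there is therefore a rational $r>0$ such that $Z_r>0$ and the first zero $T_r$ after $r$ is less than $\zeta$. On $[r,T_r)$, the process $\log Z$ is a continuous local martingale plus a drift of rate at least $(\beta-\kappa/2)/Z$. This rate is positive near $T_r$. The local martingale must then tend to $-\infty$ as $t\uparrow T_r$. This has probability zero, since it is a time-changed Brownian motion. Thus $Z>0$ on $(0,\zeta)$. Apply this to one function $\phi$ supported in each rational interval.\qed

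\subsection{Proof of Theorem \ref{t3}}

Let $\gamma<1/2$, so that $d_*<1$. Dyadic intervals are taken closed on the left and open on the right. The next two lemmas are proved in Section \ref{s4}.

\begin{lemma}\label{lup}
Fix $0<t_-<t_+$ and $0<\eps<(1-d_*)/4$. There are events $B(j,Q)$, indexed by $j\in\mathbb Z$ and the dyadic intervals $Q$ of length at most one meeting $[t_-,t_+]$, such that
\[
\P(B(j,Q))\le Cw(j)^{1/2}|Q|^{1-d_*-3\eps}
\]
and the following holds. If $t\in[t_-,t_+]$ and $X_t\not\equiv0$ on $[j,j+1]$, then $B(j,Q)$ occurs for some $Q\ni t$.
\end{lemma}

\begin{lemma}\label{llow}
Fix a bounded open interval $O$ and $\lambda\in(0,1)$. There is $C_1$ such that, for all small $\tau$ and all $s\ge0$, the following event has conditional probability at least $1/4$ given $\cF_s$. Either $\la X_t,w\ra\notin(\lambda,1/\lambda)$ for some $t\in[s,s+C_1\tau^{d_*}]$, or this time interval contains a closed interval of length $\tau/2$ throughout which $X_t\not\equiv0$ on $O$.
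\end{lemma}

\begin{proof}[Proof of Theorem \ref{t3} assuming Lemmas \ref{lup} and \ref{llow}]
Since $\alpha>1$, we have $\sum_jw(j)^{1/2}<\infty$. For fixed $t$, Lemma \ref{lup} gives $\P(X_t\not\equiv0\text{ on }[j,j+1])\le Cw(j)^{1/2}$. So $S(X_t)$ is compact by the Borel--Cantelli lemma. The same estimate gives
\[
\E\sum_j\sum_Q|Q|^{d_*+4\eps}1_{B(j,Q)}\le C\sum_jw(j)^{1/2}\sum_{n\ge0}2^{-n\eps}<\infty .
\]
For every $R$, the times in $[t_-,t_+]$ with unbounded support are covered by those $Q$ for which $B(j,Q)$ occurs with some $|j|\ge R$. Letting $R\to\infty$, we see that this set has zero Hausdorff measure in dimension $d_*+4\eps$. This proves the upper bound.

For the lower bound, fix $\eps>0$ and put $\beta=(1+\eps)/d_*$. Apply Lemma \ref{llow} with $\tau=2\cdot2^{-\beta n}$. A dyadic interval of length $2^{-n}$ contains at least $c2^{n\eps}$ disjoint windows of length $C_1\tau^{d_*}$. The probability that the event of the lemma fails in all of them is at most $(3/4)^{c2^{n\eps}}$. The process $\la X_t,w\ra$ is continuous and positive on $(0,\zeta)$. So the Borel--Cantelli lemma, applied for all rational $\lambda$ and $O$, shows that the following holds almost surely. For each rational interval $O$, each compact interval $E_0\subset(0,\zeta)$ and all large $n$, every dyadic subinterval of $E_0$ of length $2^{-n}$ contains a closed interval of length $2^{-\beta n}$ throughout which $X_t\not\equiv0$ on $O$.

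Enumerate the rational intervals as $O_1,O_2,\dots$, and choose $n_1<n_2<\cdots$ large enough, with $n_k/n_{k-1}\to\infty$. We build sets $E_0\supset E_1\supset\cdots$, where $E_k$ is a finite union of closed intervals of length $\ell_k=2^{-\beta n_k}$ and $\ell_0=|E_0|$. In each interval of $E_{k-1}$, select $m_k=\lfloor\ell_{k-1}2^{n_k}/4\rfloor$ dyadic intervals of length $2^{-n_k}$, separated by gaps of at least $2^{-n_k}$. In each of these, keep an interval of length $\ell_k$ throughout which $X_t\not\equiv0$ on $O_k$. Then $S(X_t)=\R$ for all $t\in\bigcap_kE_k$. The standard bound for such Cantor sets \cite[Example 4.6]{Fal03} gives
\[
\dim\bigcap_kE_k\ge\liminf_{k\to\infty}\frac{\log(m_1\cdots m_{k-1})}{-\log(m_k2^{-n_k})}=\frac1\beta=\frac{d_*}{1+\eps}.
\]
Let $\eps\downarrow0$ along a sequence.
\end{proof}

\section{Covariation of two solutions}\label{s3}

We now prove Proposition \ref{pkey}. Denote the given interval, its length and the given stopping time by $I_0$, $b_0$ and $T_0$. Let $K=126$, and let $L\ge K$ be an integer to be chosen. In this section, $c$ and $C$ depend only on $\alpha$ and $\gamma$, while $C_L$ may also depend on $L$. Define
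\[
b_n=b_0L^{-n},\quad \lambda_n=\lambda K^n,\quad m_n=\lambda_nb_n^{1+\alpha},\quad m_n'=\lambda_nb_{n+1}^{1+\alpha},\quad \delta_n=b_n^{1+\alpha+\eta},
\]
where $n\ge0$, and $n=-1$ is also allowed in $b_n$ and $\delta_n$. We assume $b_0^\eta L^{1+\alpha}\le1/4$, so that $\delta_n\le m_n'/4$.

\subsection{The induction}

Fix $r>0$. Let $T_*$ be the minimum of $T_0$ and the first time at which $|U_t(x)-U_t(y)|\ge\eps/2$ for some $x,y\in5I_0$ with $|x-y|\le r$. A triple $(I,T_1,T_2)$ is called \emph{$n$-admissible} if $|I|=b_n$, $5I\subset5I_0$, $T_1\le T_2\le T_*$ are stopping times, and on $\{T_1<T_2\}$,
\[
\int_{2I}U_{T_1}\le\delta_{n-1}\qquad\text{and}\qquad\Lambda_t(I)\le\lambda_n\ \text{ for all }t\in[T_1,T_2].
\]
Measure the size of the time interval by
\[
|T_1,T_2|_n=\E(T_2-T_1)+L^{-1}b_n^\alpha\,\P(T_1<T_2).
\]
Let $\varphi_n$ be the least nonnegative number such that every $n$-admissible triple satisfies
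\begin{equation}\label{phi}
\E\int_{T_1}^{T_2}\!\!\int_I\Gamma\le\varphi_n\,m_nb_n\,|T_1,T_2|_n .
\end{equation}
It is finite, because $\Gamma\le1$ on the domain of integration.

Moreover, $\varphi_n=0$ for all large $n$. Indeed, $\Lambda_t(I)\le\lambda_n$ implies $\min_IU_t\le C\lambda_nb_n^\alpha$, and this bound tends to zero as $n\to\infty$. Once it is less than $\eps/2$ and $b_n\le r$, we have $U\le\eps$, and hence $\Gamma=0$, on the domain of integration. This is the only place where $\eps$ enters.

\begin{lemma}\label{lstep}
Let $(I,T_1,T_2)$ be $n$-admissible. Put $Z^X=\la X,\phi_1^I\ra$, $Z^Y=\la Y,\phi_1^I\ra$ and $\ell=|T_1,T_2|_n$. Then
\begin{align}
\E\int_{T_1}^{T_2}\la U_t,\phi_3^I\ra\,dt&\le C_L\lambda_n^2b_n^\eta\,m_n\ell,\label{a1}\\
\E\big[Z^X_{T_2}Z^Y_{T_2};T_1<T_2\big]&\le\big(C\varphi_{n+1}+C_L\lambda_n^3b_n^\eta\big)\,m_nb_n\ell .\label{a2}
\end{align}
Furthermore,
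\begin{equation}\label{a3}
\varphi_n\le C\varphi_{n+1}+C_L\lambda_n^3b_n^\eta .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pkey} assuming Lemma \ref{lstep}]
The constant $C$ in \eqref{a3} does not depend on $L$. Fix $L$ so that $CK^3L^{-\eta}\le1/2$, and define $b_*$ by $b_*^\eta L^{1+\alpha}=1/4$. Backward induction from a level at which $\varphi_n=0$ gives $\varphi_n\le2C_L\lambda_n^3b_n^\eta$ for all $n$. The triple $(I_0,0,T_*)$ is $0$-admissible, $|0,T_*|_0\le2b_0^\alpha$, and $Z^X_0=0$. Hence \eqref{a1} and \eqref{a2} give the required bounds with $T_*$ in place of $T_0$. By uniform continuity, almost surely $T_*=T_0$ for all small $r$. Let $r\downarrow0$ and apply Fatou's lemma.
\end{proof}

\subsection{Proof of Lemma \ref{lstep}}

We write $b,m,m',\delta$ for $b_n,m_n,m_n',\delta_n$, and $\phi_j$ for $\phi_j^I$. Set $\mathsf t=\E(T_2-T_1)$ and $\mathsf p=\P(T_1<T_2)$. Put
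\[
\bar Z^X=\la X,\phi_3\ra,\qquad\bar Z^Y=\la Y,\phi_3\ra,\qquad\bar Z=\bar Z^X+\bar Z^Y,\qquad\hat Z=\la U,\phi_4\ra,
\]
so that $Z^X\le\bar Z^X$ and $Z^Y\le\bar Z^Y$. All pathwise statements below refer to $t\in[T_1,T_2]$ on the event $\{T_1<T_2\}$. By \eqref{cut} and admissibility, each of these processes is at most $Cm$, and its drift is at most $Cb\lambda_n$ in absolute value. All stochastic integrals below have bounded integrands, and so have mean zero.

\medskip\noindent\emph{Step 1: the local mass is rarely above $\delta$.} Since $\Gamma\ge0$ and $X,Y\le1$ on $5I$, Jensen's inequality gives
\[
\frac{d[\hat Z]_t}{dt}\ge\int_{4I}\big(X_t^{2\bar\gamma}+Y_t^{2\bar\gamma}\big)\ge c\,b^{1-2\bar\gamma}\bar Z_t^{2\bar\gamma}.
\]
On the other hand, It\^o's formula for $\hat Z^2$ gives
\[
\E\big([\hat Z]_{T_2}-[\hat Z]_{T_1}\big)\le Cm^2\mathsf p+Cmb\lambda_n\mathsf t\le C_L\lambda_n^2b^{2+\alpha}\ell .
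\]
Consequently
\begin{equation}\label{occ}
\E\int_{T_1}^{T_2}1_{\{\bar Z_t>\delta\}}\,dt\le C_L\lambda_n^2\,b^{1+\alpha-2\alpha\bar\gamma-2\bar\gamma\eta}\,\ell\le C_L\lambda_n^2b^\eta\ell .
\end{equation}
The last inequality uses the definition of $\eta$, and is where the condition $\gamma<\gamma_*$ is needed. Since $\bar Z\le\delta+Cm1_{\{\bar Z>\delta\}}$ and $\delta\le b^\eta m$, we obtain \eqref{a1}.

\medskip\noindent\emph{Step 2: passage to the next scale.} Set $\rho_0=T_1$ and, for $j\ge1$,
\[
\sigma_j=T_2\wedge\inf\{t\ge\rho_{j-1}:\bar Z_t\le\delta\},\qquad
\rho_j=T_2\wedge\inf\{t\ge\sigma_j:\bar Z_t\ge m'\}.
\]
Call the intervals $[\sigma_j,\rho_j)$ \emph{low} and the intervals $[\rho_{j-1},\sigma_j)$ \emph{high}. We have $\bar Z\le m'$ on low intervals and $\bar Z>\delta$ on high ones. The number $\nu$ of nonempty low intervals is finite by continuity. Each of them starts with $\bar Z\le\delta\le m'/4$, and each but the last ends with $\bar Z=m'$. Hence
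\[
\sum_j(\bar Z_{\rho_j}-\bar Z_{\sigma_j})\ge\tfrac34m'\nu-m'1_{\{T_1<T_2\}} .
\]
The left side has expectation at most $Cb\lambda_n\mathsf t$. As $b\lambda_n/m'=Lb_{n+1}^{-\alpha}$, we get $\E\nu\le2\mathsf p+CLb_{n+1}^{-\alpha}\mathsf t$. It follows that
\begin{equation}\label{cyc}
\sum_j|\sigma_j,\rho_j|_{n+1}\le C\ell,\qquad \E\nu\le C_Lb^{-\alpha}\ell .
\end{equation}

Divide $2I$ into $2L$ intervals $I'$ of length $b_{n+1}$. We check that each triple $(I',\sigma_j,\rho_j)$ is $(n+1)$-admissible. We have $5I'\subset5I$ and $2I'\subset3I$. So on $\{\sigma_j<\rho_j\}$ we have $\int_{2I'}U_{\sigma_j}\le\bar Z_{\sigma_j}\le\delta_n$. For $y\notin3I$ we have $|y-x_{I'}|\ge(b+|y-x_I|)/5$. Therefore, for $t\in[\sigma_j,\rho_j]$,
\[
\Lambda_t(I')\le b_{n+1}^{-1-\alpha}\bar Z_t+5^{1+\alpha}\Lambda_t(I)\le K\lambda_n=\lambda_{n+1}.
\]
Apply \eqref{phi} to these triples and sum over $I'$ and $j$. By \eqref{cyc} and $m_{n+1}=Km'$,
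\begin{equation}\label{child}
\E\sum_j\int_{\sigma_j}^{\rho_j}\!\!\int_{2I}\Gamma\le2L\cdot\varphi_{n+1}m_{n+1}b_{n+1}\cdot C\ell\le C\varphi_{n+1}m'b\,\ell .
\end{equation}

\medskip\noindent\emph{Step 3: the overlap of $X$ and $Y$.} Define
\[
F=\frac{Z^X\bar Z^Y+Z^Y\bar Z^X}{m'}\ \text{ on low intervals},\qquad F=Z^X\wedge Z^Y\ \text{ on high intervals},
\]
and let $F_{T_2}$ be the left limit at $T_2$. We regard $T_1$ as the start of a high interval, possibly empty, so the initial value is at most $\delta_{n-1}$.

At a switch from high to low we have $\bar Z\le\delta$. The new value of $F$ is then at most $\bar Z^2/m'\le\delta$, so $F$ increases by at most $\delta$. At a switch from low to high we have $\bar Z=m'$. Since $Z^X\bar Z^Y+Z^Y\bar Z^X\ge(Z^X\wedge Z^Y)\bar Z$, the process $F$ does not increase.

On a low interval, It\^o's formula shows that the drift of $F$ is at most
\[
\frac{Cb\lambda_n\bar Z}{m'}+\frac2{m'}\int_{2I}\Gamma .
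\]
On a high interval, Tanaka's formula writes $F$ as a martingale, plus a drift of rate at most $Cb\lambda_n$, minus an increasing process. Adding these contributions,
\begin{align*}
\E[F_{T_2};T_1<T_2]\le{}&\delta_{n-1}\mathsf p+\delta\,\E\nu+Cb\lambda_n\,\E\int_{T_1}^{T_2}\Big(\frac{\bar Z_t}{m'}+1_{\{\bar Z_t>\delta\}}\Big)dt\\
&+\frac2{m'}\,\E\sum_j\int_{\sigma_j}^{\rho_j}\!\!\int_{2I}\Gamma .
\end{align*}
The first two terms are at most $C_Lb^{1+\eta}\ell$, by \eqref{cyc}. The third is at most $C_L\lambda_n^3b^{1+\eta}\ell$, by \eqref{a1} and \eqref{occ}. The fourth is at most $C\varphi_{n+1}b\ell$, by \eqref{child}. On both kinds of interval we have $Z^XZ^Y\le CmF$. This proves \eqref{a2}.

\medskip\noindent\emph{Step 4: back to the covariation.} It\^o's formula for $Z^XZ^Y$ gives
\[
\E\int_{T_1}^{T_2}\la\Gamma_t,\phi_1^2\ra\,dt\le\E\big[Z^X_{T_2}Z^Y_{T_2};T_1<T_2\big]+Cb\lambda_n\,\E\int_{T_1}^{T_2}\bar Z_t\,dt .
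\]
Since $\phi_1\ge1_I$, the bound \eqref{a3} follows from \eqref{a1} and \eqref{a2}.\qed

\section{Lifetimes of small clusters}\label{s4}

Throughout this section $\gamma<1/2$.

\subsection{Proof of Lemma \ref{lup}}

Constants may depend on $X_0$, $t_\pm$ and $\eps$, but not on $j$, $t$ or $n$. Put $\lambda=w(j)$. Since $\E X_s=P_sX_0\le Cw$ for $s\le t_+$, we have
\begin{equation}\label{first}
\E\la X_s,w(\cdot-j)\ra\le C\lambda,\qquad \E X(s,y)\le C\lambda\quad\text{for }y\in[j-1,j+2].
\end{equation}
Fix $n_0\ge1$ with $2^{1-n_0}\le t_-$. For $t\in[t_-,t_+]$ and $n\ge n_0$, define
\[
\tau_n=2^{-n},\qquad t_n=\tau_n(\lfloor2^nt\rfloor-1),\qquad I_n=[j-\tfrac1n,\,j+1+\tfrac1n],\qquad \mu_n=\tau_n^{d_*+2\eps}.
\]
Then $t_n\uparrow t$ and $t_{n+1}-t_n\in\{\tau_n/2,\tau_n\}$. Consider the martingale
\[
M^n_s=\la X_s,P_{t_{n+1}-s}1_{I_n}\ra,\qquad t_n\le s\le t_{n+1}.
\]
Let $R_n$ be the first time in this window at which $M^n\ge\mu_n$, with $R_n=\infty$ if there is none. Put
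\[
G_n=\{R_k=\infty\text{ for all }n_0\le k<n\}\in\cF_{t_n},\qquad a_n=\E[M^n_{t_n};G_n].
\]

The event $G_n\setminus G_{n+1}$ depends on $t$ only through the dyadic interval $Q\ni t$ of length $\tau_{n+1}$. We take it to be $B(j,Q)$, and let $B(j,Q)=\emptyset$ if $|Q|\ge\tau_{n_0}$. On $\bigcap_nG_n$ we have $\int_{I_n}X_{t_{n+1}}<\mu_n$ for all $n$, so $X_t\equiv0$ on $[j,j+1]$ by continuity. By the maximal inequality, $\P(G_n\setminus G_{n+1})\le a_n/\mu_n$. It therefore suffices to prove
\begin{equation}\label{an}
a_n\le Cn^6\tau_n\lambda^{1/2}.
\end{equation}

By \eqref{ker}, $P_r1_{I_{n+1}}\le1_{I_n}+Cn^6\tau_nw(\cdot-j)$ for $r\le2\tau_n$. For $s\in[t_n,t_{n+1}]$ we have $G_{n+1}\subset G_n\cap\{R_n>s\}$. The martingale property and \eqref{first} then give
\begin{equation}\label{an1}
a_{n+1}\le\E\Big[\int_{I_n}X_s;\ G_n,\ R_n>s\Big]+Cn^6\tau_n\lambda .
\end{equation}
We average this over $s\in[t_{n+1}-\tau_n/4,t_{n+1}]$, using
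\[
X\le g^{1-2\gamma}X^{2\gamma}+X1_{\{X>g\}},\qquad g=\tau_n^{-\eps}h(\tau_n).
\]

For the first term, note that $P_r1_{I_n}\ge c$ on $I_n$ for $r\le1$, so $d[M^n]_s\ge c\int_{I_n}X_s^{2\gamma}\,ds$. On $\{R_n>t_n\}$, the martingale stopped at $R_n$ stays in $[0,\mu_n]$. Its conditional second moment is thus at most $\mu_nM^n_{t_n}$, and
\[
\E\Big[\int_{t_n}^{R_n\wedge t_{n+1}}\!\!\int_{I_n}X^{2\gamma};\ G_n\Big]\le C\mu_na_n .
\]
By \eqref{scal}, the first term contributes at most $C\tau_n^{-1}g^{1-2\gamma}\mu_na_n\le C\tau_n^\eps a_n$.

For the second term, let $y\in I_n$, and note that $s-t_n\in[\tau_n/4,\tau_n]$. The point $y$ lies in a subinterval of $I_n$ of length $\tau_n^{1/\alpha}$, so \eqref{ker} gives
\[
p_{s-t_n}(y-\cdot)\le C\tau_n^{-1/\alpha}P_{t_{n+1}-t_n}1_{I_n}.
\]
On $\{R_n>t_n\}$, it follows that $P_{s-t_n}X_{t_n}(y)\le C\tau_n^{-1/\alpha}\mu_n\le Ch(\tau_n)$. By \eqref{m3} with $k\ge1+2/\eps$,
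\[
\E\big[X(s,y)1_{\{X(s,y)>g\}};R_n>t_n\big]\le Cg^{1-k}h(\tau_n)^k\le C\tau_n^2 .
\]
By \eqref{first}, this expectation is also at most $C\lambda$. It is therefore at most $C\tau_n\lambda^{1/2}$.

Altogether, \eqref{an1} becomes $a_{n+1}\le C\tau_n^\eps a_n+Cn^6\tau_n\lambda^{1/2}$. Since $a_{n_0}\le C\lambda$ and $\tau_n^\eps\to0$, this implies \eqref{an}.\qed

\subsection{Proof of Lemma \ref{llow}}

Choose $\phi\in C_c^\infty(O)$ with values in $[0,1]$, equal to one on some interval, and such that every set $\{\phi\ge a\}$ is an interval. Put $Z=\la X,\phi\ra$ and $h=h(\tau)$. Constants may depend on $O$, $\phi$ and $\lambda$. We will choose first $K$, then $K'$, and then take $\tau$ small. Note that $\tau=o(\tau^{d_*})$ and $\tau=o(h)$. Call a time $t$ \emph{regular} if $\la X_t,w\ra\in(\lambda,1/\lambda)$.

\medskip\noindent\emph{Step 1: mass accumulates.} Let $\sigma$ be the first time $t\ge s$ which is not regular or at which $Z_t\ge K'\tau^{d_*}$. On $[s,\sigma)$, the drift of $Z$ is at least $c$ by \eqref{gen}, if $\tau$ is small. Optional stopping gives $\E((\sigma-s)\wedge1\mid\cF_s)\le CK'\tau^{d_*}$. So $\sigma\le s+2CK'\tau^{d_*}$ with conditional probability at least $1/2$.

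If $\sigma$ is not regular, the event of the lemma has occurred. Otherwise $z=Z_\sigma\ge K'\tau^{d_*}$. It remains to show that, with probability at least $1/2$ given $\cF_\sigma$, the interval $[\sigma,\sigma+2\tau]$ contains either an irregular time or an interval of the required kind. In the rest of the proof, we condition on $\cF_\sigma$ and measure time from $\sigma$.

\medskip\noindent\emph{Step 2: the mass survives until it concentrates.} Put $V_r(x)=P_{2\tau-r}X_r(x)$ and
\[
R=\tau\wedge\inf\Big\{r\ge0:\max_{x\in S(\phi)}V_r(x)\ge Kh\Big\}.
\]
For $x\in S(\phi)$, the martingale $V(x)$ stays in $[0,Kh]$ up to time $R$, unless $R=0$. Hence
\[
\E\int_0^R\!\!\int p_{2\tau-r}(x-y)^2X(r,y)^{2\gamma}\,dy\,dr\le Kh\,V_0(x).
\]
Every $y$ lies in an interval of length $\tau^{1/\alpha}$ on which $\phi\ge\phi(y)$. So for $r\le\tau$,
\[
\int\phi(x)^2p_{2\tau-r}(x-y)^2\,dx\ge c\tau^{-1/\alpha}\phi(y)^2 .
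\]
Also $P_{2\tau}\phi\le\phi+C\tau w$, by \eqref{gen}. Integrate the bound on $V(x)$ against $\phi(x)^2dx$ and use \eqref{scal} to get
\[
\E\big([Z]_R-[Z]_0\big)\le CK\tau^{d_*}\la V_0,\phi\ra\le CK\tau^{d_*}(z+C\tau)\le C\frac K{K'}z^2 .
\]
If all times in $[0,\tau]$ are regular, the drift changes $Z$ by at most $C\tau\le z/4$. Take $K'/K$ large. By Doob's inequality, outside an event of probability $1/4$, either there is an irregular time or $Z>0$ on $[0,R]$. This gives the required interval when $R=\tau$.

\medskip\noindent\emph{Step 3: concentrated mass survives.} On $\{R<\tau\}$, let $x$ be the leftmost maximizer of $V_R$ in $S(\phi)$, and put $v=V_R(x)\ge Kh$. For $R\le r\le3\tau/2$, Jensen's inequality gives
\[
\frac{d[V(x)]_r}{dr}\le C\tau^{-1/\alpha}\int p_{2\tau-r}(x-y)X(r,y)^{2\gamma}\,dy\le C\tau^{-1/\alpha}V_r(x)^{2\gamma}.
\]
Use Jensen's inequality again, together with \eqref{scal}. Given the past at time $R$, the expected quadratic variation over $[R,3\tau/2]$ is at most
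\[
Ch^{2-2\gamma}v^{2\gamma}\le CK^{2\gamma-2}v^2 .
\]
For large $K$, Doob's inequality shows that $V_r(x)\ge v/2$ throughout $[R,3\tau/2]$, except with probability $1/4$. If $r$ is regular and $X_r\equiv0$ on $O$, then \eqref{ker} gives $V_r(x)\le C\tau<v/2$. So we obtain either an irregular time or the interval $[R,R+\tau/2]$. The exceptional events of Steps 2 and 3 have total probability at most $1/2$, as required.\qed

\appendix
\section{Proof of Lemma \ref{lmom}}\label{app}

We begin with the 3P inequality (cf.\ \cite{BJ07}). By \eqref{ker}, the smaller of $p_r(x-y)$ and $p_{r'}(y-z)$ is at most $Cp_{r+r'}(x-z)$, and the larger is at most $C(r^{-1/\alpha}+r'^{-1/\alpha})$. For $f\ge0$, it follows that
\[
p_r(x-y)P_{r'}f(y)\le C(r^{-1/\alpha}+r'^{-1/\alpha})P_{r+r'}f(x).
\]
Multiply by $p_r(x-y)P_{r'}f(y)$ and integrate in $y$ to get
\begin{equation}\label{3p}
\int p_r(x-y)^2\big(P_{r'}f(y)\big)^2dy\le C(r^{-1/\alpha}+r'^{-1/\alpha})\big(P_{r+r'}f(x)\big)^2 .
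\end{equation}

Let $g=K(A+h)$, where $K\ge1$ will be chosen below. This variable is $\cF_s$-measurable. For $(r,y)\in(0,\tau]\times\R$, define
\begin{gather*}
u(r,y)=\|D(s+r,y)\|_k+g,\qquad v(r,y)=P_r(|D_s|+g)(y),\\
\cK f(r,y)=\int_0^r\!\!\int p_{r-r'}(y-y')^2f(r',y')\,dy'\,dr' .
\end{gather*}
By \eqref{3p} and \eqref{scal}, there is a constant $C_0$ such that
\[
\cK(v^2)\le C_0h^{2-2\gamma}v^2,\qquad \cK1\le C_0h^{2-2\gamma}.
\]
We have $|X^\gamma-Y^\gamma|\le|D|^\gamma\le g^{\gamma-1}(|D|+g)$. The conditional Burkholder and Minkowski inequalities therefore give
\begin{equation}\label{bdg}
\|D(s+r,y)-P_rD_s(y)\|_k^2\le C_kg^{2\gamma-2}\,\cK(u^2)(r,y).
\end{equation}
Since $g\ge Kh$, it follows that
\[
u^2\le2v^2+2C_k(Kh)^{2\gamma-2}\,\cK(u^2).
\]
Choose $K$ so that $2C_kC_0K^{2\gamma-2}\le1/2$, and iterate this inequality. After $n$ steps, the remainder has expectation at most $2^{-n}\sup_{r,y}\E u(r,y)^2$. This tends to zero, because all moments of $X$ and $Y$ are bounded. Hence $u^2\le4v^2$, and
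\[
\cK(u^2)(\tau,x)\le4C_0h^{2-2\gamma}(A+g)^2\le Ch^{2-2\gamma}(A+h)^2 .
\]
This proves \eqref{m2}. Inserting it in \eqref{bdg} gives \eqref{m1}. Finally, \eqref{m3} follows from \eqref{m1} with $Y=0$.\qed

\end{document}
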